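\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\sym}{\mathrm{sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Mass of holomorphic cusp forms on thin sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every holomorphic Hecke eigenform of large weight $k$ on a compact Shimura curve has the expected mass on almost every translate of any set that is spread over $k^{\varepsilon}$ balls of radius $k^{-1/2}$. This gives quantum unique ergodicity on almost every geodesic segment and almost every disc, nearly down to the Planck scale. There are applications to large values, $L^p$-norms and zeros. For the modular group the same results hold for all but $O(K^{\eta})$ forms of weight at most $K$, for any $\eta>0$.
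\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset G=PSL_2(\mathbb{R})$ be the modular group, or the cocompact lattice given by the norm one units of an Eichler order in an indefinite quaternion division algebra over $\mathbb{Q}$. Let $f\in S_k(\Gamma)$ be a Hecke eigenform of even weight $k$ and put $F(z)=y^{k/2}f(z)$. All quotients carry their invariant probability measures, and we normalize $\|F\|_2=1$. The function $|F|$ fluctuates on the \emph{Planck scale} $k^{-1/2}$. One expects it to behave like the modulus of a complex Gaussian field, so that $|F|^2$ should average to $1$ over any set that is large compared with this scale.

For fixed open sets on the modular surface this is a theorem of Holowinsky and Soundararajan \cite{HS}. Their proof needs a cusp, and we know of no published proof for cocompact $\Gamma$; Nelson \cite{Ne} reduced that case to unproved bounds for Hecke eigenvalues along quadratic polynomials. Finer questions were taken up by Blomer, Khan and Young \cite{BKY}, again for the modular group. They conjectured the Gaussian value $\|F\|_4^4\to 2$, proved $\|F\|_4^4\ll k^{1/3+\varepsilon}$, and bounded the mass of $F$ on the vertical geodesic by $k^{1/4+\varepsilon}$. Young \cite{Y} conjectured that this restricted mass equidistributes. The bound $\|F\|_4\ll 1$ is known under the Riemann hypothesis \cite{Ze}, while unconditional equidistribution for individual forms reaches sets whose size is a small negative power of $\log k$ \cite{LMR}.

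Our main result gives the expected mass on almost every translate of an \emph{arbitrary} set, provided only that it is spread over a small power of $k$ Planck cells. We write $B(z,r)\subset\HH$ for a hyperbolic disc.

\begin{theorem}\label{main}
Let $\Gamma$ be cocompact and $\varepsilon>0$. There is $c=c(\varepsilon)>0$ with the following property. Let $\kappa$ be a probability measure on $\HH$, supported in a disc of radius $1$, such that
\begin{equation}\label{spread}
 \kappa\bigl(B(z,k^{-1/2})\bigr)\le k^{-\varepsilon}\qquad\text{for all }z\in\HH .
\end{equation}
Then every Hecke eigenform of weight $k$ satisfies
\begin{equation}\label{maineq}
 \int_{\Gamma\backslash G}\Bigl|\int_{\HH}|F(gz)|^2\,d\kappa(z)-1\Bigr|\,dg\ll_{\Gamma,\varepsilon}(\log\log k)^{-c}.
\end{equation}
\end{theorem}

The measure may live on a curve, a fractal or a finite set, and it may depend on $f$. Two special cases deserve mention.

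\begin{corollary}\label{cor}
Let $\Gamma$ be cocompact and $k^{-1/2+\varepsilon}\le r\le 1$. For some $c=c(\varepsilon)>0$ we have
\begin{align}
 \int_{\Gamma\backslash G}\Bigl|\frac1r\int_0^r|F(g\cdot ie^{t})|^2\,dt-1\Bigr|\,dg&\ll(\log\log k)^{-c},\label{geod}\\
 \int_{\Gamma\backslash \HH}\Bigl|\frac1{\area B(z,r)}\int_{B(z,r)}|F|^2-1\Bigr|\,dz&\ll(\log\log k)^{-c}.\label{disc}
\end{align}
\end{corollary}

Thus restricted quantum unique ergodicity holds on almost every geodesic segment, even a very short one. The estimate \eqref{disc} contains ordinary mass equidistribution on $\Gamma\backslash\HH$.

It is essential that \eqref{maineq} is a first moment. For Maa{\ss} forms, Humphries \cite{Hu} obtained equidistribution in almost every shrinking disc from the Lindel\"of hypothesis by bounding the variance, and their fourth moment is now understood unconditionally \cite{Ki,RW}. For holomorphic forms a bounded variance at $r=k^{-1/2+\varepsilon}$ would give $\|F\|_4\ll k^{O(\varepsilon)}$, which remains open. We do not prove this bound, nor do we treat a prescribed geodesic. We can show, however, that only a polynomially small part of the mass stands in the way of the former.

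\begin{theorem}\label{large}
Let $\Gamma$ be cocompact. For every $\alpha>0$ there is $c=c(\alpha)>0$ such that
\[
 \int_{|F|>k^{\alpha}}|F|^2\ll k^{-c}.
\]
Consequently $\|F\|_p=k^{o(1)}$ for each fixed $0<p<2$.
\end{theorem}

The second assertion follows from the first, because $\frac12\le\int_{|F|\le k^\alpha}|F|^2\le k^{\alpha(2-p)}\|F\|_p^p$ for large $k$.

Rudnick \cite{Ru} showed that equidistribution of mass implies equidistribution of zeros. Lester, Matom\"aki and Radziwi{\l}{\l} \cite{LMR} expect this to persist in discs of radius $k^{-1/2+\varepsilon}$. For a disc with prescribed centre on the modular surface they reach $k^{-1/8+\varepsilon}$ under the Lindel\"of hypothesis. We obtain the full range for almost all centres.

\begin{theorem}\label{zeros}
Let $\Gamma$ be cocompact and $k^{-1/2+\varepsilon}\le r\le1$. There is $c=c(\varepsilon)>0$ such that, for all $z\in\Gamma\backslash\HH$ outside a set of measure $O((\log\log k)^{-c})$, the number of zeros of $f$ in $B(z,r)$, counted with multiplicity, is
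\[
 \frac{k}{4\pi}\area B(z,r)\,\bigl(1+O((\log\log k)^{-c})\bigr).
\]
\end{theorem}

For the modular group we have to exclude a very thin set of forms.

\begin{theorem}\label{modular}
Let $\Gamma=PSL_2(\mathbb{Z})$ and $0<\delta_0\le1/8$. All the preceding results hold, with constants depending also on $\delta_0$, for every $f$ such that
\begin{equation}\label{zerofree}
 L(s,\sym^2f)\ne0\qquad\text{for }\Re s>1-\delta_0,\quad|\Im s|\le k .
\end{equation}
In particular, for any $\eta>0$ they hold for all but $O(K^{\eta})$ of the $\asymp K^2$ eigenforms of weight at most $K$, and hence for every eigenform in almost every weight.
\end{theorem}

The hypothesis \eqref{zerofree} only serves to ensure that the Hecke eigenvalues $\lambda(\ell)$ of $f$ at primes are not almost all tiny. Without it we must amplify with squares of primes, along which Eisenstein series show no cancellation.

\medskip

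The proofs use neither Fourier expansions nor Watson's formula. We arrange values of $F$ in a matrix whose rows are indexed by Hecke neighbours of $g$ and whose columns are indexed by the support of $\kappa$. Each prime $q$ imposes one linear relation among $q+2$ rows. Since $\sum1/q$ diverges, together these relations are very restrictive. We show that if \eqref{maineq} fails, then the columns have a large component in a subspace of tiny relative dimension (Proposition \ref{lower}).

On the other hand, no such component $Y$ exists (Proposition \ref{upper}). A matrix has \emph{two} absolute values, $(YY^*)^{1/2}$ and $(Y^*Y)^{1/2}$, and amplification forces both to have Hecke eigenvalues without cancellation. By a zero density estimate such automorphic representations are rare. But the $(z,z')$ entry of $(Y^*Y)^{1/2}$ has Casimir eigenvalue close to $k^2\sinh^2(d(z,z')/2)$, and the support of $\kappa$ determines too many distances.

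Several ingredients have precedents. The divergence of $\sum 1/q$ plays a similar role in the work of Tao \cite{Ta} and Helfgott--Radziwi{\l}{\l} \cite{HR} on multiplicative functions. The amplifier is that of Iwaniec and Sarnak \cite{IS}, and Hecke relations were used to rule out concentration of mass in \cite{BL}. The regrouping in \eqref{kato} is close in spirit to \cite{MV}, and we regard $F$ as a microlocalized vector as in \cite{NV}.

\section{Hecke operators and test matrices}\label{sec2}

In this section we fix notation and state the two propositions on which everything rests. In Subsection \ref{deduce} we derive Theorems \ref{main} and \ref{large} from them. Both kinds of $\Gamma$ are treated at once: we assume \eqref{zerofree} for the modular group, and put $\delta_0=1/8$ otherwise. The weight is large, and implied constants may depend on $\Gamma$, $\delta_0$ and fixed exponents.

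\subsection{The adelic quotient}
Let $\mathbf{G}$ be the unit group of the underlying quaternion algebra modulo its centre, let $\cX=\mathbf{G}(\mathbb{Q})\backslash\mathbf{G}(\mathbb{A})$, and let $U=\prod U_p$ be the image of the units of the completed order. Then $\cX/U=\Gamma\backslash G$. Integrals without a specified domain, inner products of functions, and norms $\|\cdot\|_2$ refer to $\cX$, also for functions with values in a Hilbert space. We write $\mathbb{E}a=\int a$.

A prime $q$ is \emph{good} if it divides neither the discriminant nor the level. Then $PGL_2(\mathbb{Q}_q)/U_q$ is a tree. We denote by $V_q$ the \emph{star} formed by its base vertex $o$ and the $q+1$ neighbours of $o$, called leaves. For $U_q$-invariant $a$ we have
\[
 T_qa(x)=q^{-1/2}\sum_{w\text{ leaf}}a(xw),\qquad T_{q^2}=T_q^2-1 .
\]
Both operators are combinations of right translations with non-negative coefficients. We only require $f$ to be an eigenform at good primes. By Jacquet--Langlands and Deligne its eigenvalues $\lambda(q)$ lie in $[-2,2]$.

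Let $L_0^2\subset L^2(\cX)$ be the orthogonal complement of the one-dimensional representations. On $L_0^2$ we have \cite{KS}
\begin{equation}\label{KS}
 \|T_q\|\le2q^{7/64}.
\end{equation}
A non-trivial quadratic idele class character of $\mathbb{Q}$ is non-trivial on $\hat{\mathbb{Z}}^\times$. Hence $a-\mathbb{E}a\in L_0^2$ whenever $a$ is invariant under a subgroup of $U$ whose reduced norms cover $\hat{\mathbb{Z}}^\times$ modulo squares.

\subsection{The archimedean place}
Let
\[
 \xi_0=\tfrac12\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right),\quad
 \xi_1=\tfrac12\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right),\quad
 \xi_2=\tfrac12\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right),\qquad
 \Omega=\xi_0^2-\xi_1^2-\xi_2^2 .
\]
The Casimir operator $\Omega$ is the positive Laplacian in weight $0$, and
\begin{equation}\label{form}
 \langle\Omega v,v\rangle=\|\xi_1v\|_2^2+\|\xi_2v\|_2^2-\|\xi_0v\|_2^2 .
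\end{equation}
We lift $F$ to $\Gamma\backslash G$ as usual. Then $\xi_0F=\frac{ik}2F$ and $\Omega F=\frac k2(1-\frac k2)F$, so $\|\xi_1F\|_2^2+\|\xi_2F\|_2^2=k/2$.

For $z\in B(i,1)$ let $h_z\in G$ be upper triangular with $h_zi=z$. Put $F_z(x)=F(xh_z)$ and $e_z=\mathrm{Ad}(h_z)\xi_0$. With the invariant form $(\xi,\xi')=-2\tr(\xi\xi')$ we have $(e_z,e_{z'})=\cosh d(z,z')$. Expanding $\mathrm{Ad}(h_z^{-1})\xi_j$ in our basis gives
\begin{equation}\label{micro}
 \|\xi_jF_z-i\mu_j(z)F_z\|_2\ll k^{1/2},\qquad\mu_j(z)=\tfrac k2(\xi_j,e_z).
\end{equation}
To a probability measure $\kappa$ on $B(i,1)$ we attach the function
\begin{equation}\label{X}
 X:\Gamma\backslash G\to L^2(\kappa),\qquad X(x)=(F_z(x))_z .
\end{equation}
It satisfies $\|X\|_2=1$, $T_qX=\lambda(q)X$ and $\|X(g)\|^2=\int_\HH|F(gz)|^2d\kappa(z)$. We also record the bound
\begin{equation}\label{submean}
 |F(z)|^2\ll k\int_{B(z,k^{-1/2})}|F|^2,
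\end{equation}
which follows from the mean value inequality in the disc model centred at $z$.

\subsection{Test matrices}
For a finite set $S$ of good primes let $V_S=\prod_{q\in S}V_q$ and $U_S=\prod_{q\in S}U_q$. We give $V_S$ the uniform probability measure. For a matrix $A$ indexed by $V_S$ we write $\tau(A)=\tr(A)/|V_S|$ and $|A|_p=\tau(|A|^p)^{1/p}$, and $\|A\|$ is the operator norm. If $Y$ is a $U_S$-invariant function with values in a Hilbert space $\mathcal{H}$, we put
\[
 Y_S(x)=(Y(xw))_{w\in V_S}\in\ell^2(V_S)\otimes\mathcal{H},
\]
so that $\|Y_S\|_2=\|Y\|_2$.

A matrix-valued function $P$ on $\cX$ is \emph{equivariant} if it is $U_p$-invariant for $p\notin S$ and $P(xu)_{w,w'}=P(x)_{uw,uw'}$ for $u\in U_S$. This property is preserved by products, means and functional calculus. The common stabilizer in $U_q$ of two points of $V_q$ contains a conjugate of the diagonal torus. Therefore
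\begin{equation}\label{meanzero}
 \text{the entries of $P-\mathbb{E}P$ lie in $L_0^2$.}
\end{equation}
A \emph{test matrix on $S$} is an equivariant function $P$ whose values are Hermitian with $\|P(x)\|\le1$. We let $\Lip(P)$ be the least constant such that $\|P(x\exp\xi)-P(x)\|\le\Lip(P)|\xi|$ for all $\xi$ in the Lie algebra of $G$. For $S=\emptyset$ a test matrix is a function $\Gamma\backslash G\to[-1,1]$.

Let $W_q(t)$ be the symmetric matrix indexed by $V_q$ with unit diagonal, whose entries at distance $1$ and $2$ are
\[
 \Phi_1(t)=\frac{t\sqrt q}{q+1},\qquad\Phi_2(t)=\frac{t^2}{q+1}-\frac1q .
\]
For $\mathbf{t}=(t_q)_{q\in S}$ put $W_S(\mathbf{t})=\bigotimes_qW_q(t_q)$. The operator $\Phi_j(T_q)$ is the average over the sphere of radius $j$. So if $\nu_Y$ is the joint spectral measure of $Y$ for the $T_q$, $q\in S$, then every constant matrix $A$ satisfies
\begin{equation}\label{gram}
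 \langle AY_S,Y_S\rangle=\int_{\mathbb{R}^S}\tau\bigl(AW_S(\mathbf{t})\bigr)\,d\nu_Y(\mathbf{t}).
\end{equation}
We abbreviate $W_S=W_S((\lambda(q))_q)$. The eigenvalues of $W_q(\lambda(q))$ are $0$, then $1+\lambda(q)^2q/(q+1)\le5$, and $1-\Phi_2\in[0,1+1/q]$ with multiplicity $q$. Thus
\begin{equation}\label{Wp}
 1\le|W_S|_p\le(\log Q)^{O_p(1)}\qquad\text{for }S\subset[1,Q],\ Q\ge3,\ p\ge1 .
\end{equation}

\subsection{Two propositions}\label{deduce}
The first proposition is proved in Section \ref{sec3} and the second in Section \ref{sec5}. In both, $X$ is given by \eqref{X}.

\begin{proposition}\label{lower}
For every $A\ge1$ there is $c>0$ such that the following holds for $Q$ sufficiently large in terms of $A$ and $\Gamma$. Suppose that $\psi:\Gamma\backslash G\to[-1,1]$ has mean zero and $|\langle\psi X,X\rangle|\ge(\log Q)^{-c}$. Then there is a test matrix $P$ on some $S\subset[1,Q]$ with
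\[
 \Lip(P)\le\Lip(\psi)\log Q,\qquad\int\tau(P^2)\le Q^{-A},\qquad\langle PX_S,X_S\rangle\ge Q^{-1}.
\]
\end{proposition}

\begin{proposition}\label{upper}
For every $0<\gamma\le1$ there is $0<\delta\le\gamma/100$ with the following property. Let $R\ge k^\gamma$ and $R^4k^{-1/2}\le r\le1$. Suppose that $\kappa$ is supported in $B(i,r)$ and
\begin{equation}\label{NC}
 \int_{\Gamma\backslash G}\ \sup_{\zeta\in\HH}\int_{B(\zeta,r/R)}|F(gz)|^2\,d\kappa(z)\,dg\le k^{-\gamma}.
\end{equation}
Let $(\log k)^{1/\delta^2}\le L\le k^\delta$, and let $P$ be a test matrix on $S\subset[1,\sqrt{\log k}]$ with $\Lip(P)\le k^{1/2}(\log k)^2$ and $\int\tau(P^2)\le L^{-3}$. Then
\[
 \langle PX_S,X_S\rangle\ll L^{-\delta/8}.
\]
\end{proposition}

To get started we need \eqref{NC} for one measure. This is supplied by the next lemma, which is proved in Section \ref{sec4}.

\begin{lemma}\label{atoms}
Let $0<\alpha\le1/10$, $R=k^{\alpha/8}$ and $r=R^4k^{-1/2}$. The normalized area measure on $B(i,r)$ satisfies \eqref{NC} for some $\gamma=\gamma(\alpha)\in(0,\alpha/8]$.
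\end{lemma}

\begin{proof}[Proof of Theorem \ref{large}]
We may assume $\alpha\le1/10$, and we take $r$ and $\kappa$ from Lemma \ref{atoms}. Let $Z=\{z\in\HH:|F(z)|>k^\alpha\}$ and $P(z)=\min(1,(2-d(z,Z)/r)_+)$. On the support of $P$ we have $\int_{B(z,3r)}|F|^2\gg k^{2\alpha-1}$ by \eqref{submean}, whereas the mean of this integral over $z$ is $O(r^2)=O(k^{\alpha-1})$. Hence $\int P^2\ll k^{-\alpha}$. Proposition \ref{upper} with $S=\emptyset$ and $L=k^\delta$ gives
\[
 \int_{\Gamma\backslash Z}|F|^2\le\langle PX,X\rangle\ll k^{-\delta^2/8}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume first that $\kappa$ satisfies the hypotheses of Proposition \ref{upper}. Put $m(g)=\|X(g)\|^2-1$. By \eqref{micro} we have $\|\xi_jm\|_1\ll k^{1/2}$. Let $\psi_0$ be the convolution of $\operatorname{sgn}m$ with a smooth probability density on $G$ at scale $k^{-1/2}/\log k$, and let $\psi=\frac12(\psi_0-\mathbb{E}\psi_0)$. Then
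\[
 \Lip(\psi)\ll k^{1/2}\log k,\qquad\langle\psi X,X\rangle=\tfrac12\|m\|_1+O(1/\log k).
\]
Take $Q=\sqrt{\log k}$, $A=6/\delta^2$ and $L=(\log k)^{1/\delta^2}$. If $\langle\psi X,X\rangle\ge(\log Q)^{-c}$, the two propositions give $(\log k)^{-1/2}\ll L^{-\delta/8}\le(\log k)^{-1}$, which is absurd. This proves \eqref{maineq} for such $\kappa$.

For general $\kappa$ we use that the left hand side of \eqref{maineq} is convex in $\kappa$, at most $2$, and unchanged when $\kappa$ is translated. Suppose that $\kappa$ is supported in $B(i,1)$, and let $n=\lceil20/\varepsilon\rceil$ and $R=\lfloor k^{1/(2n)}\rfloor$; we may assume $\varepsilon\le1$. Let $I_j(z)$ be the square containing $z$ in the Euclidean grid of mesh $R^{-j}$. By \eqref{spread},
\[
 \kappa(I_{n-5}(z))\le O(R^{10}k^{-\varepsilon})\le R^{-n\varepsilon}.
\]
Let $j(z)$ be the least $j\in[1,n-6]$ with $\kappa(I_{j+1}(z))\le R^{-\varepsilon/2}\kappa(I_j(z))$. If there is no such $j$, then $\kappa(I_1(z))\le R^{-n\varepsilon/2}\le R^{-10}$. These points have total mass $O(R^{-8})$, and we discard them.

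For a square $I$ of mesh $R^{-j}$ let $\kappa_I$ be the restriction of $\kappa$ to $\{z\in I:j(z)=j\}$. The $\kappa_I$ of mass at most $R^{-\varepsilon/4}\kappa(I)$ have total mass at most $nR^{-\varepsilon/4}$, and we discard them too. After normalization and translation, each remaining $\kappa_I$ is supported in $B(i,r)$ with $r=10R^{-j}\in[R^4k^{-1/2},1]$, and gives mass $O(R^{-\varepsilon/4})$ to every disc of radius $r/R$. By Theorem \ref{large} the left hand side of \eqref{NC} is then $\ll k^{2\alpha}R^{-\varepsilon/4}+k^{-c(\alpha)}$. For small $\alpha$ this gives \eqref{NC} with some $\gamma=\gamma(\varepsilon)>0$, so the first part of the proof applies to each piece.
\end{proof}

\section{Construction of a sparse test matrix}\label{sec3}

Here we prove Proposition \ref{lower}. The Hecke relation at $q$ says that $X_{\{q\}}(x)$ is annihilated by the orthogonal projection $E_q$ onto the vector $(-\lambda(q)\sqrt q,1,\dots,1)\in\ell^2(V_q)$, where the first coordinate belongs to $o$. These projections commute with $U_q$. Say that a test matrix $P$ on $S$ has \emph{type} $(M,\mu)$ if
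\[
 \langle PX_S,X_S\rangle\ge M\qquad\text{and}\qquad\int\tau(\omega P^2)\le\mu\quad\text{for }\omega=1\text{ and }\omega=W_S .
\]
We need two lemmas. The first is a form of mixing, and the second squares both $M$ and $\mu$.

\begin{lemma}\label{mix}
Let $v_1,v_2,v_3\in V_q$ with $v_1\notin\{v_2,v_3\}$, and suppose that $v_2=v_3$ or $v_1\ne o$. Let $a\in L_0^2$ be $U_q$-invariant, and let $a'\in L^2(\cX)$ be invariant under the common stabilizer of $v_2$ and $v_3$ in $PGL_2(\mathbb{Q}_q)$. Then
\[
 \langle a(\cdot\,v_1),a'\rangle\ll q^{-1/3}\|a\|_2\|a'\|_2 .
\]
The same holds for vector-valued functions.
\end{lemma}

\begin{lemma}\label{step}
There are absolute constants $0<c_1\le1\le C_1$ with the following property. Let $p>2$, $0<\theta\le1$, and let $L$ be large in terms of $\theta$. Let $P$ be a test matrix on $S$ of type $(M,\mu)$ with $M,\mu>0$. Let $S'$ be a finite set of good primes $q\ge L$, disjoint from $S$, with $\theta\le\sum_{q\in S'}1/q\le1$. Then there is a test matrix $P'$ on $S\cup S'$ with $\Lip(P')\le2\Lip(P)$ and of type
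\[
 \Bigl(c_1\theta^2M^2-L^{-1/2},\ \ C_1\bigl(\mu^2+L^{-1/3}|W_S|_p\,\mu^{1-1/p}\bigr)\Bigr).
\]
\end{lemma}

Put $y=\log Q$ and $p=20A$. By \eqref{Wp} there is $C_2=C_2(A)\ge1$ with $|W_S|_p\le y^{C_2}$ for all $S\subset[1,Q]$. Choose $n$ such that $y_0=2^{-n-1}y$ lies in $[12C_2\log y,24C_2\log y)$, and put $y_j=2^jy_0$. Then
\begin{equation}\label{absorb}
 L^{-1/3}|W_S|_p\le L^{-1/4}\qquad\text{for }L\ge e^{y_0}.
\end{equation}
We set $\eta=1/(100C_2)$, $m=\lceil3A/\eta\rceil$ and $c=3^{-m}/10$.

Let $S_0$ consist of the primes $q\equiv1\pmod4$ in $(e^{y_0},Q]$. Put
\[
 J_0=\bigotimes_{q\in S_0}(1-E_q),\qquad\Psi(x)=\operatorname{diag}(\psi(xw))_{w\in V_{S_0}},\qquad P_0=\Psi J_0\Psi .
\]
This is a test matrix with $0\le P_0\le1$ and $\Lip(P_0)\le2\Lip(\psi)$. As the projection $J_0$ fixes $X_{S_0}$,
\[
 \langle P_0X_{S_0},X_{S_0}\rangle=\|J_0\Psi X_{S_0}\|_2^2\ge|\langle\psi X,X\rangle|^2\ge y^{-2c}.
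\]
Both choices of $\omega$ are positive semidefinite with unit diagonal. By Lemma \ref{mix} and Cauchy--Schwarz,
\begin{align*}
 \int\tau(\omega P_0^2)\le\int\tau(\omega P_0)&=\frac1{|V_{S_0}|}\sum_{w,w'}\omega_{w',w}(J_0)_{w,w'}\langle\psi(\cdot\,w),\psi(\cdot\,w')\rangle\\
 &\le\tau(J_0)+O\bigl(e^{-y_0/3}|\omega|_2\bigr).
\end{align*}
Since $\tau(J_0)=\prod(1-\frac1{q+2})\ll(y_0/y)^{1/2}$, the matrix $P_0$ has type $(y^{-2c},y^{-1/3})$.

For $j=0,\dots,n-1$ we now apply Lemma \ref{step} with $\theta=1/3$ and the primes $q\equiv3\pmod4$ in $(e^{y_j},e^{y_{j+1}}]$. By \eqref{absorb} and induction, the $j$th matrix has type
\[
 \bigl(18c_1^{-1}e^{-cy_j},\ (2C_1)^{-1}e^{-\eta y_j}\bigr)\qquad(0\le j\le n).
\]
As $y_n=y/2$, we have reached the type $(Q^{-c},Q^{-\eta/2})$.

Finally we use the primes $q\equiv3\pmod4$ in the intervals $(Q^{(m+i-1)/(2m)},Q^{(m+i)/(2m)}]$, $1\le i\le m$, with $\theta=1/(5m)$. For $c\le u\le1/10$ and $\eta/2\le a\le A$, each such step turns the type $(Q^{-u},Q^{-a})$ into $(Q^{-3u},Q^{-a-\eta/3})$, because $L^{-1/4}\mu^{-1/p}\le Q^{-1/8+1/20}$. After at most $m$ steps we have $a\ge A$ and still $u\le1/10$. The Lipschitz constant has grown by a factor of at most $2^{n+m+1}\le y$. This proves Proposition \ref{lower}, subject to the two lemmas.

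\begin{proof}[Proof of Lemma \ref{mix}]
If $v_2=v_3$, then $a'=a''(\cdot\,v_2)$ with $a''$ invariant under $U_q$. The inner product is $\langle\Phi_j(T_q)a,a''\rangle$ with $j=1$ or $2$, and we apply \eqref{KS}. Otherwise $v_1$ is a leaf. The common stabilizer lies in $U_q$ and permutes the leaves other than $v_2,v_3$ transitively. Averaging over it replaces $a(\cdot\,v_1)$ by a function within $O(\|a\|_2/q)$ of $\Phi_1(T_q)a$, and \eqref{KS} applies again.
\end{proof}

\begin{proof}[Proof of Lemma \ref{step}]
On $\ell^2(V_{S'})$ put
\[
 J(s)=\bigotimes_{q\in S'}(1-sE_q),\qquad\beta=\tau(J(\tfrac12)),\qquad\tilde J=J(1)-2\beta J(\tfrac12)+\beta^2,
\]
and let $J$ be $\tilde J$ with its diagonal deleted. Then $\|J\|\le8$, $\tau(\tilde J)\le0$ and $1-\beta\gg\theta$. Let $D=(1+\mu^{-1}\mathbb{E}P^2)^{-1/2}$, a constant matrix on $\ell^2(V_S)$. We define $P'$ by its blocks
\[
 P'(x)_{w,w'}=\tfrac18J_{w,w'}\,P(xw)D^2P(xw')\qquad(w,w'\in V_{S'}).
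\]
This is $\frac18D^2\otimes J$ multiplied on both sides by $\operatorname{diag}(P(xw))_w$. So $P'$ is a test matrix and $\Lip(P')\le2\Lip(P)$.

\emph{The lower bound.} Let $Y=DPX_S$, so that $\|Y\|_2\le1$. The matrices $W_{S'}(\mathbf{t})$ have unit diagonal, and $\tau(\tilde J)\le 0$. Hence \eqref{gram} gives
\[
 8\langle P'X_{S\cup S'},X_{S\cup S'}\rangle=\langle JY_{S'},Y_{S'}\rangle\ge\int_{\mathbb{R}^{S'}}\tau\bigl(\tilde JW_{S'}(\mathbf{t})\bigr)\,d\nu_Y(\mathbf{t}).
\]
A direct calculation shows that
\[
 s_q:=\tau(E_qW_q(t_q))=\frac{q\,(t_q-\lambda(q))^2}{(q+2)(q\lambda(q)^2+q+1)},
\]
which lies in $[0,1]$ on the support of $\nu_Y$. The integrand equals
\[
 \Bigl(\prod_q(1-\tfrac12s_q)-\beta\Bigr)^2-\Delta(\mathbf{t}),\qquad\Delta(\mathbf{t})=\prod_q(1-\tfrac12s_q)^2-\prod_q(1-s_q).
\]
As in \eqref{meanzero}, $Y-\mathbb{E}Y$ has entries in $L_0^2$. On this part of the spectrum \eqref{KS} gives $\Delta\le\sum s_q^2\ll L^{-9/16}$. On the constants we have $s_q\ge1/6$, and $|S'|\ge\theta L$, so $\Delta\le(11/12)^{\theta L}$. Thus the integrand is everywhere at least $-L^{-1/2}$.

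At $\mathbf{t}=(\lambda(q))_q$ the integrand equals $(1-\beta)^2$. The function $Z=D^{-1}X_S$ lies in the corresponding joint eigenspace, and
\[
 \langle Y,Z\rangle\ge M,\qquad\|Z\|_2^2=1+\mu^{-1}\tau(W_S\,\mathbb{E}P^2)\le2 .
\]
So $\nu_Y$ has an atom of mass at least $M^2/2$ there, and the lower bound follows.

\emph{The upper bound.} Let $\omega\otimes\omega'$ be $1\otimes1$ or $W_S\otimes W_{S'}$. Put $a_1=PD$, $a_2=DP^2D$ and $a_3=a_1^*$. Then
\begin{equation}\label{triple}
 \int\tau\bigl((\omega\otimes\omega')P'^2\bigr)=\frac1{64|V_{S'}|}\sum_{w_1\ne w_2\ne w_3}\omega'_{w_3,w_1}J_{w_1,w_2}J_{w_2,w_3}\,I(w_1,w_2,w_3),
\end{equation}
where $I=\int\tau(\omega\,a_1(xw_1)a_2(xw_2)a_3(xw_3))\,dx$.

Let $u_q=(1,q^{-1/2},\dots,q^{-1/2})^t$, so that $u_q^tu_q\le3$. The absolute values of the entries of $\omega'$ and of $J/3$ are bounded by the entries of $\bigotimes(1+3u_qu_q^t)$. Since $\tau((1+3u_qu_q^t)^3)=1+O(1/q)$ and $\sum1/q\le1$, the absolute values of the coefficients of $I$ in \eqref{triple} have sum $O(1)$. It remains to bound a single $I$.

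The $a_i$ are equivariant contractions with $\int|a_i|_2^2\le\mu$. Suppose that Lemma \ref{mix} applies at some prime of $S'$, with the coordinate of $w_i$ in the role of $v_1$. By \eqref{meanzero} and H\"older's inequality with $\frac1p+\frac1s=\frac12$, we may then replace $a_i(xw_i)$ by $\mathbb{E}a_i$ at a cost
\[
 \ll L^{-1/3}\mu^{1/2}\,|\omega|_p\Bigl(\int|a_l|_s^s\Bigr)^{1/s}\le L^{-1/3}|W_S|_p\,\mu^{1-1/p},
\]
where $a_l$ is one of the other factors.

If $w_1=w_3$, we replace the middle factor in this way. Since $0\le\mathbb{E}a_2\le\mu$ and $a_1a_1^*\le P^2$, what remains is at most $\mu\int\tau(\omega P^2)\le\mu^2$.

If the $w_i$ are distinct, choose a prime at which their coordinates are not all equal. If two of the coordinates agree, we replace the third factor; if all differ, we replace a factor whose coordinate is a leaf. A second application separates the two remaining factors. We are left with
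\[
 \tau\bigl(\omega\,\mathbb{E}a_1\,\mathbb{E}a_2\,(\mathbb{E}a_1)^*\bigr)\le\mu\,\tau\bigl(\omega\,\mathbb{E}(a_1a_1^*)\bigr)\le\mu^2 .
\]
This proves the lemma.
\end{proof}

\section{Amplification}\label{sec4}

Let $0<\delta\le\delta_0$ be fixed and $(\log k)^{1/\delta^2}\le L\le k$. Fix a smooth $\phi\ge0$, supported in $[1,2]$ and not identically zero. For $j\in\{1,2\}$ put
\[
 \cA=\frac1L\sum_{\ell\text{ prime}}\phi(\ell/L)(\log\ell)\,T_{\ell^j},\qquad\text{so that }\|\cA\|\ll L .
\]
We shall use two published estimates. For a cuspidal representation $\pi$ of $GL(n)$ over $\mathbb{Q}$ with unitary central character trivial on the positive reals, let $C(\pi)$ be the analytic conductor. Let $N_\pi(1-\delta,T)$ count the zeros of $L(s,\pi)$ with $\Re s>1-\delta$ and $|\Im s|\le T$. Thorner and Zaman \cite[Theorem 1.2]{TZ} proved
\begin{equation}\label{density}
 \sum_{C(\pi)\le Q}N_\pi(1-\delta,T)\ll_n(QT)^{10^7n^4\delta}\qquad(Q,T\ge1).
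\end{equation}
From \cite[Lemmas 2.1--2.3]{ST} we have, summing over unramified primes,
\begin{equation}\label{RS}
 \sum_\ell\frac{|\lambda_\pi(\ell)|^2\log\ell}{\ell^{1+\delta/2}}\ll_{n,\delta}\log(2C(\pi)).
\end{equation}
The map $f\mapsto\sym^2f$ is injective on normalized eigenforms of level one \cite{Ra}. So \eqref{density} shows that \eqref{zerofree} fails for at most $O(K^{10^{10}\delta_0})$ forms of weight at most $K$, which is the last assertion of Theorem \ref{modular}.

Suppose that $\pi$ is cuspidal on $GL(2)$, or is a cuspidal symmetric square, with bounded level and $C(\pi)\le k^{O(1)}$. The explicit formula \cite[Chapter 5]{IK}, with \eqref{KS} to bound the prime powers, gives
\begin{equation}\label{explicit}
 \sum_\ell\phi(\ell/L)(\log\ell)\lambda_\pi(\ell)=-\sum_\rho\tilde\phi(\rho)L^\rho+O(L^{3/4}\log k),
\end{equation}
where $\tilde\phi$ is the Mellin transform. This is $O(L^{1-\delta}\log k)$ if $N_\pi(1-\delta,k)=0$.

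We choose $j$ such that
\begin{equation}\label{nondeg}
 \frac1L\sum_\ell\phi(\ell/L)(\log\ell)|\lambda(\ell^j)|\gg1 .
\end{equation}
This is possible because $|\lambda(\ell)|+|\lambda(\ell^2)|\ge1$. For the modular group we insist on $j=1$. In that case \eqref{nondeg} follows from $2|\lambda(\ell)|\ge1+\lambda(\ell^2)$, \eqref{zerofree} and \eqref{explicit}.

Let $Z,Y,b,b'$ be functions with values in Hilbert spaces, invariant under $U_\ell$ for the primes $\ell\in[L,2L]$. Suppose that $\|Z\|_2=1$, that $T_\ell Z=\lambda(\ell)Z$, and that
\begin{equation}\label{dominate}
 |\langle Y(x),Y(x')\rangle|^2\le\langle b(x),b(x')\rangle\,\langle b'(x),b'(x')\rangle
\end{equation}
for all $x,x'$, both factors on the right being non-negative. Let $\cA_f$ be $\cA$ with the signs of $\lambda(\ell^j)$ inserted. By \eqref{nondeg} we have $\langle Y,Z\rangle\ll\|\cA_fY\|_2$. Expanding the square, and applying \eqref{dominate} and Cauchy--Schwarz, we obtain
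\begin{equation}\label{amp}
 |\langle Y,Z\rangle|^2\ll\|\cA b\|_2\,\|\cA b'\|_2 .
\end{equation}

\begin{lemma}\label{spectral}
Let $\sigma$ be an infinite-dimensional representation in the spectral decomposition of $L^2(\cX)$, unramified at the primes in $[L,2L]$, with Casimir eigenvalue $|\Lambda|\le k^4$. Let $a(\sigma)$ be the eigenvalue of $\cA$ on $\sigma$.

\textup{(a)} If the arithmetic conductor of $\sigma$ is at most $k$, then $a(\sigma)\ll L^{\delta/2}\log k$.

\textup{(b)} There is a set $\mathcal{T}\subset[0,k^2]$, independent of $\sigma$, with $0\in\mathcal{T}$ and $|\mathcal{T}|\ll k^{C_0\delta}$ for an absolute constant $C_0$, such that the following holds. If $\sigma$ has a $U$-fixed vector and
\[
 \Lambda\notin\mathcal{E}:=(-\infty,\tfrac14]\cup\{\tfrac14+t^2:t\in\mathbb{R},\ \operatorname{dist}(t,\mathcal{T})\le1\},
\]
then $a(\sigma)\ll L^{-\delta}\log k$.
\end{lemma}

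\begin{proof}
We transfer $\sigma$ to $GL(2)$. Part (a) is trivial for Eisenstein series. Otherwise it follows from \eqref{RS} and $|\lambda_\sigma(\ell^j)|\le1+|\lambda_\sigma(\ell)|^2$.

For (b), suppose first that $\sigma$ is cuspidal, and let $\pi=\sym^j\sigma$. If $j=2$, then $\Gamma$ is cocompact, so $\sigma$ has a twisted Steinberg component and is not dihedral. Thus $\pi$ is cuspidal in all cases \cite{GJ}. It determines $\Lambda=\frac14+t^2$. By \eqref{density}, only $O(k^{C_0\delta})$ real values $t\ge0$ arise from $\pi$ with $N_\pi(1-\delta,k)>0$. We put these in $\mathcal{T}$ and apply \eqref{explicit} to all other $\sigma$.

Eisenstein series occur only for the modular group, where $j=1$ and $\lambda_\sigma(\ell)=\ell^{it}+\ell^{-it}$. We add to $\mathcal{T}$ all integers in $[0,k^2]$ within $k^\delta+1$ of $0$ or of the ordinate of a zero of $\zeta(s)$ with real part greater than $1-\delta$. By \eqref{density} there are $O(k^{C_0\delta})$ of them. For the remaining $t$, these zeros and the pole contribute negligibly to the explicit formula for $\zeta(s\pm it)$, by the rapid decay of $\tilde\phi$.
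\end{proof}

\begin{proof}[Proof of Lemma \ref{atoms}]
Put $\rho=r/R$ and $m_s(z)=\int_{B(z,s)}|F|^2$. Let
\[
 H=\{\zeta\in\HH:m_\rho(\zeta)\ge R^{-1/10}m_{5r}(\zeta)\},
\]
and let $H_s$ be its $s$-neighbourhood. Distinguishing whether or not the centre of the small disc lies in $H$, we see that the left hand side of \eqref{NC} is
\[
 \ll R^{-1/10}+M,\qquad M=\int_{\Gamma\backslash H_\rho}|F|^2 .
\]
Each disc of radius $\rho$ centred in $H\cap B(z,2r)$ carries at least a fraction $R^{-1/10}$ of $m_{3r}(z)$. So at most $R^{1/10}$ of these discs can be pairwise disjoint, and
\begin{equation}\label{isolated}
 \area\bigl(H_{3\rho}\cap B(z,r)\bigr)\ll R^{1/10}\rho^2\qquad\text{for all }z .
\end{equation}

Let $Z$ be the function \eqref{X} for the normalized area measure on $B(i,\rho)$, and put $Y(g)=1_{H_{2\rho}}(gi)Z(g)$. Then $\langle Y,Z\rangle\ge M$. Define
\[
 b(z)=\frac1\rho\Bigl(3-\frac{d(z,H)}\rho\Bigr)_+\Bigl(\int_\HH\Bigl(2-\frac{d(z,\zeta)}\rho\Bigr)_+^2|F(\zeta)|^2\,d\zeta\Bigr)^{1/2}.
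\]
We have $\|Y(g)\|\le b(gi)$, so \eqref{amp} with $b'=b$ gives $M\ll\|\cA b\|_2$. Moreover $b+\rho|\nabla b|\ll\rho^{-1}m_{3\rho}^{1/2}$, whence $\|b\|_2\ll1$ and $\|\nabla b\|_2\ll1/\rho$. The part of $b$ with spectral parameter $t\ge t_1:=R^{1/10}/\rho$ therefore has norm $O(R^{-1/10})$.

Let $t_0\in\mathcal{T}$ with $t_0\le t_1+1$. Fix an even Schwartz function $h\ge0$ with $h(0)=2$ that extends to an entire function of exponential type at most $1$. Let $\varphi(z,\zeta)$ be the point pair invariant with Selberg transform $h(r(t-t_0))+h(r(t+t_0))$, see \cite[Chapter 1]{Iw}. It is supported in $d(z,\zeta)\le r$, and by Plancherel's formula
\[
 \int_\HH\varphi(z,\zeta)^2\,d\zeta\ll\frac{t_0+1/r}{r}\ll\frac{R^{1/10}}{\rho r}.
\]
The transform is at least $1$ for real $t$ with $|t-t_0|\le1$. If $t_0=0$, it is also at least $1$ at the eigenvalues in $[0,\frac14]$. Since $b$ is supported in $H_{3\rho}$, Cauchy--Schwarz and \eqref{isolated} show that the corresponding part of $b$ has squared norm at most
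\[
 \|\varphi*b\|_2^2\ll R^{1/10}\rho^2\cdot\frac{R^{1/10}}{\rho r}=R^{-4/5}.
\]
By Lemma \ref{spectral}(b) we conclude that
\[
 M\ll L^{-\delta}\log k+L\bigl(R^{-1/10}+k^{C_0\delta}R^{-2/5}\bigr).
\]
The lemma follows on taking $L=R^{1/20}$ and $\delta$ so small that $k^{C_0\delta}\le R^{1/10}$.
\end{proof}

\section{Proof of Proposition \ref{upper}}\label{sec5}

We take $\delta=\min(\delta_0,\gamma/(100C_0))$, where we may assume $C_0\ge1$, and we write $\mu=L^{-3}$. Note that $N:=|V_S|=k^{o(1)}$. Let $\mathbf{F}(x,z)=(F_z(xw))_w\in\ell^2(V_S)$. We regard $X_S(x)$ as the Hilbert--Schmidt operator $L^2(\kappa)\to\ell^2(V_S)$ with kernel $\mathbf{F}(x,z)$, and put
\[
 Y=PX_S,\qquad b=(YY^*)^{1/2},\qquad b'=(Y^*Y)^{1/2}.
\]
In this section operator-valued functions are measured in the unnormalized Hilbert--Schmidt norm, so $\|b\|_2=\|b'\|_2\le1$. The function $b$ is equivariant, and $b'$ is $U$-invariant. We identify $b'$ with its kernel $b'(x;z,z')\in L^2(\cX\times\HH^2)$, where $\HH^2$ carries $\kappa\times\kappa$. Put
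\[
 \Lambda(z,z')=k^2\sinh^2\bigl(\tfrac12d(z,z')\bigr),\qquad\Delta=k^2r^2R^{-3}\ge kR^5 .
\]
We postpone the proofs of the following two lemmas.

\begin{lemma}\label{casimir}
The projection of $b$ onto $|\Omega|>k^4$ has norm $O(1/k)$. The projection of $b'$ onto $|\Omega-\Lambda(z,z')|\ge\Delta$ has squared norm $O(R^{-1}(\log k)^4)$.
\end{lemma}

\begin{lemma}\label{incidence}
Let $m$ be a finite measure on $B(i,r)$, let $m^*=\sup_\zeta m(B(\zeta,r/R))$ and let $t\ge0$. Then
\[
 (m\times m)\{(z,z'):|\Lambda(z,z')-t^2|\le2\Delta\}\ll m(\HH)^{3/2}(m^*)^{1/2}.
\]
\end{lemma}

We begin with $b$, whose mean has to be made small. We have
\[
 \tr\mathbb{E}b\le\int\|P\|_\HS\|X_S\|_\HS\le(N\mu)^{1/2}.
\]
Let $\Pi$ be the spectral projection of the constant matrix $\mathbb{E}b$ for the interval $[0,\mu^{1/4}N^{-1/2}]$. Then $\tau(1-\Pi)\le\mu^{1/4}$ and $\|\mathbb{E}(\Pi b\Pi)\|_\HS^2\le\mu^{3/4}$. By \eqref{gram} and \eqref{Wp},
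\[
 \|(1-\Pi)X_S\|_2^2=\tau((1-\Pi)W_S)\le\mu^{1/8}|W_S|_2\ll L^{-1/4}.
\]
It is therefore enough to bound $\langle\Pi Y,X_S\rangle$.

By polar decomposition we can write $\Pi Y=uv$, where $u=\Pi b^{1/2}$ and $v^*v=b'$. If subscripts denote values at two points of $\cX$, then
\begin{equation}\label{kato}
\begin{split}
 |\tr(v_1^*u_1^*u_2v_2)|^2&\le\|u_1^*u_2\|_\HS^2\,\|v_2v_1^*\|_\HS^2\\
 &=\tr(\Pi b_1\Pi\cdot\Pi b_2\Pi)\,\tr(b_1'b_2').
\end{split}
\end{equation}
This is \eqref{dominate}, so \eqref{amp} gives
\begin{equation}\label{two}
 |\langle\Pi Y,X_S\rangle|^2\ll\|\cA(\Pi b\Pi)\|_2\,\|\cA b'\|_2 .
\end{equation}
The entries of $\Pi b\Pi$ are invariant under the principal congruence subgroups at $q\in S$, so only conductors $\ll N^2$ occur in their spectral expansions. By \eqref{meanzero}, Lemma \ref{spectral}(a) and Lemma \ref{casimir},
\begin{equation}\label{left}
 \|\cA(\Pi b\Pi)\|_2\ll L\mu^{3/8}+L^{\delta/2}\log k+L/k\ll L^{\delta/2}\log k .
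\end{equation}

We turn to $b'$. Let $b''$ be its projection onto the part of the spectrum where $\Omega\in\mathcal{E}$ or $|\Omega|>k^4$. Let $\mathcal{R}$ be the set of pairs $(z,z')$ with $|\Lambda(z,z')-t^2|\le2\Delta$ for some $t\in\mathcal{T}$. We have $0\le\Lambda(z,z')\ll k^2$ and $\Delta\ge kR^5$. So for $(z,z')\notin\mathcal{R}$, this part of the spectrum is at distance at least $\Delta$ from $\Lambda(z,z')$. Lemma \ref{casimir} gives
\begin{equation}\label{bpp}
 \|b''\|_2^2\ll R^{-1}(\log k)^4+\int_{\cX}\iint_{\mathcal{R}}|b'(x;z,z')|^2\,d\kappa(z)\,d\kappa(z')\,dx .
\end{equation}

For fixed $x$ let $dm_x=\|\mathbf{F}(x,z)\|^2d\kappa(z)$, and put $\vartheta=k^{-\gamma/10}m_x(\HH)^{1/2}$; we may assume $\vartheta>0$. The operator $b'(x)$ has rank at most $N$. Its part with eigenvalues below $\vartheta$ therefore has squared Hilbert--Schmidt norm at most $N\vartheta^2$. The other part is $Y^*h(b)Y$ with $h(s)=s^{-1}1_{s\ge\vartheta}$, so its kernel is bounded by $\vartheta^{-1}\|\mathbf{F}(x,z)\|\,\|\mathbf{F}(x,z')\|$. By Lemma \ref{incidence}, the integral over $\mathcal{R}$ in \eqref{bpp} is
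\[
 \ll Nk^{-\gamma/5}m_x(\HH)+k^{\gamma/5+C_0\delta}\bigl(m_x(\HH)\,m_x^*\bigr)^{1/2}.
\]
Now $\int m_x(\HH)\,dx=1$, and $\int m_x^*\,dx\le k^{-\gamma}$ by \eqref{NC}. Hence $\|b''\|_2^2\ll k^{-\gamma/6}$, and Lemma \ref{spectral}(b) yields
\begin{equation}\label{right}
 \|\cA b'\|_2\ll L^{-\delta}\log k+Lk^{-\gamma/12}\ll L^{-\delta}\log k .
\end{equation}
By \eqref{left} and \eqref{right}, the right hand side of \eqref{two} is $\ll L^{-\delta/2}(\log k)^2\le L^{-\delta/4}$. This proves Proposition \ref{upper}, once the two lemmas are established.

\begin{proof}[Proof of Lemma \ref{casimir}]
Let $e^{it\mu_j}$ denote the unitary multiplication operator on $L^2(\kappa)$. Integrating \eqref{micro} and using the bound for $\Lip(P)$, we find
\[
 \|Y(\cdot\,\exp t\xi_j)-Ye^{it\mu_j}\|_2\ll|t|\,k^{1/2}(\log k)^2 .
\]
The inequality $\||A|-|A'|\|_\HS\le\sqrt2\|A-A'\|_\HS$ of Araki and Yamagami \cite{AY} gives the same bound for
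\[
 \|b(\cdot\,\exp t\xi_j)-b\|_2\qquad\text{and}\qquad\|b'(\cdot\,\exp t\xi_j)-e^{-it\mu_j}b'e^{it\mu_j}\|_2 .
\]
So $b$ and $b'$ lie in the domain of each $\xi_j$. We have $\|\xi_jb\|_2\ll k$, and
\[
 \xi_jb'=i\nu_jb'+E_j',\qquad\nu_j=\mu_j(z')-\mu_j(z)\ll kr,\qquad\|E_j'\|_2\ll k^{1/2}(\log k)^2 .
\]
Moreover
\[
 \nu_1^2+\nu_2^2-\nu_0^2=-\tfrac14k^2\,(e_{z'}-e_z,e_{z'}-e_z)=\Lambda(z,z').
\]
Let $v$ be the spectral projection of $b'$ for the operator $\Omega-\Lambda(z,z')$ and a bounded subinterval of $[\Delta,\infty)$ or of $(-\infty,-\Delta]$. This projection commutes with $\xi_j$ and with $\nu_j$. The identity \eqref{form} holds for $v$, as one sees by approximating with smooth vectors. Therefore
\[
 \Delta\|v\|_2^2\le\sum_j\bigl|\|\xi_jv\|_2^2-\|\nu_jv\|_2^2\bigr|\ll\sum_j\bigl(kr\|E_j'\|_2+\|E_j'\|_2^2\bigr)\ll k^{3/2}r(\log k)^4 .
\]
Since $k^{3/2}r/\Delta=R^3/(rk^{1/2})\le1/R$, the second assertion follows on exhausting the two half-lines. The first follows from \eqref{form} in the same way.
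\end{proof}

\begin{proof}[Proof of Lemma \ref{incidence}]
Put $s=t^2/k^2$. We may assume $s\ll r^2$, as otherwise the set is empty. Let $A_z$ be its fibre above $z=x+iy$. Since $\sinh^2(\frac12d(z,z'))=|z-z'|^2/(4yy')$, all $z'\in A_z$ satisfy
\[
 |z'-c_z|^2=4s(1+s)y^2+O(r^2R^{-3}),\qquad c_z=x+i(1+2s)y .
\]
Suppose that $d(z_1,z_2)\ge r/R$, so that $|c_{z_1}-c_{z_2}|\gg r/R$. Choose Cartesian coordinates $(u,v)$ centred at $c_{z_1}$, with $c_{z_2}$ on the $u$-axis. On $A_{z_1}\cap A_{z_2}$, subtracting the two equations determines $u\ll r$ up to $O(rR^{-2})$. Then $v^2$ is determined up to $O(r^2R^{-2})$. So the intersection is covered by $O(1)$ discs of radius $r/R$, and has mass $O(m^*)$.

The pairs with $d(z_1,z_2)<r/R$ have mass at most $m(\HH)m^*$. By Cauchy--Schwarz, the square of the quantity in the lemma is at most
\[
 m(\HH)\iint m(A_{z_1}\cap A_{z_2})\,dm(z_1)\,dm(z_2)\ll m(\HH)^3m^* .\qedhere
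\]
\end{proof}

\section{Zeros in small discs}

We deduce Theorem \ref{zeros} from \eqref{disc} by potential theory, following the approach of \cite{Ru,LMR}. We have $|F|\le k$, by \eqref{submean} in the cocompact case and by \cite[Proposition A.1]{Ru} for the modular group. Thus $v=\log(k/|F|)$ is non-negative. As a distribution on $\HH$ it satisfies
\begin{equation}\label{lelong}
 y^2(\partial_x^2+\partial_y^2)v=\frac k2-2\pi\sum_{f(\zeta)=0}\delta_\zeta .
\end{equation}

Let $\theta^3=(\log\log k)^{-c}$ be the bound in \eqref{disc} with $\varepsilon/2$ in place of $\varepsilon$, and put $s=\theta r\ge k^{-1/2+\varepsilon/2}$. Call $\zeta$ \emph{bad} if $|F|<\frac12$ throughout $B(\zeta,s)$. By \eqref{disc} the bad points have measure $O(\theta^3)$. By Markov's inequality, for all $z$ outside a set of measure $O(\theta)$, the bad points of $B(z,3r)$ have smaller area than a disc of radius $s$. Fix such a $z$.

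Every $\zeta\in B(z,2r)$ now lies within $2s$ of a point $\zeta'$ with $|F(\zeta')|\ge\frac12$. By \eqref{lelong}, the mean of $v$ over $B(\zeta',3s)$ is at most $v(\zeta')+O(ks^2)\ll ks^2$. Since $v\ge0$, the same bound holds for its mean over $B(\zeta,s)$. Hence
\[
 \int_{B(z,2r)}v\ll ks^2r^2=k\theta^2r^4 .
\]
Choose a smooth radial majorant and minorant of the indicator of $B(z,r)$ that differ from it only within distance $\theta^{1/2}r$ of the boundary. Their Laplacians are $O(\theta^{-1}r^{-2})$. Testing \eqref{lelong} against them, we find that the number of zeros in $B(z,r)$ is
\[
 \frac k{4\pi}\area B(z,r)+O(\theta^{1/2}kr^2),
\]
which proves Theorem \ref{zeros}.

\end{document}
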